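\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\MA}{{\rm MA}}
\newcommand{\PSH}{{\rm PSH}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[From upper bounds to local smoothness]{Complex Monge-Amp\`ere equations with rough densities: from upper bounds to local smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study full mass solutions of complex Monge-Amp\`ere equations in big classes on compact K\"ahler manifolds. If the density is bounded from above, we prove that the solution is smooth on every open subset of the ample locus where the density is smooth and positive. Quasi-psh poles away from that subset are allowed. The result fails for densities lying in every $L^p$, $p<\infty$, and it fails for non-closed forms in dimension at least three. For non-closed forms we remove the semipositivity assumption from a theorem of Badiane, Lu and Zeriahi. We also settle a question of Di Nezza and Lu on densities that are smooth off a divisor: the answer is yes in $L^p$ for $p>1$, and no in $L^1$.
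\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In a ball, a weak solution of the complex Monge-Amp\`ere equation with smooth positive right-hand side can be singular, as B{\l}ocki's version \cite{Blo99} of Pogorelov's example shows. On a compact K\"ahler manifold, Yau's theorem \cite{Yau78} rules this out when the density is smooth and positive everywhere. We ask what must be known about the density \emph{outside} an open set in order to get smoothness \emph{inside} it.

Let $(X,\omega)$ be a compact Hermitian manifold of dimension $n\geq2$, and $\theta$ a smooth real $(1,1)$-form. We assume that $\theta$ is big: $\theta+dd^c\rho$ dominates a Hermitian metric for some $\rho$ with analytic singularities along an analytic set $D$. For semipositive $\theta$, Badiane, Lu and Zeriahi \cite{BLZ26} proved that every bounded solution of
\begin{equation}\label{eq:CMA}
(\theta+dd^c\varphi)^n=e^{f(\cdot,\varphi)+\psi^+-\psi^-}\omega^n
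\end{equation}
is smooth in $\Omega\setminus D$. Here $f$ is smooth, and $\psi^\pm$ are quasi-psh on $X$ and smooth in the open set $\Omega$. This extends work of Sz\'ekelyhidi and Tosatti \cite{ST11}. The hypothesis constrains the second derivatives of the log-density on all of $X$. Our main result shows that in the K\"ahler case an upper bound on the density suffices.

\begin{theorem}\label{thm:main}
Assume that $\omega$ is K\"ahler and that $\theta$ is closed and big. Let $\varphi\in\PSH(X,\theta)$ have full Monge-Amp\`ere mass and satisfy
\begin{equation}\label{eq:upper}
\langle(\theta+dd^c\varphi)^n\rangle\leq e^{-\psi}\omega^n\quad\text{on }X
\end{equation}
for some quasi-psh function $\psi$. Let $U$ be an open subset of the ample locus of $\theta$ on which $\psi$ is locally bounded. Assume that $(\theta+dd^c\varphi)^n=e^{f(\cdot,\varphi)}\omega^n$ in $U$, where $f:U\times\R\to\R$.
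\begin{enumerate}
\item If $f$ is continuous, then $\varphi\in C^{1,\beta}_{\rm loc}(U)$ for every $\beta<1$.
\item If $f$ is locally $C^\alpha$, $0<\alpha<1$, then $\varphi\in C^{2,\alpha}_{\rm loc}(U)$.
\item If $f$ is smooth, then $\varphi$ is smooth in $U$.
\end{enumerate}
\end{theorem}

Outside $U$ the density is merely measurable, and it may vanish on an open set. The theorem applies to every bounded density, and to every density that grows at most polynomially along an analytic set disjoint from $U$. For bounded solutions of \eqref{eq:CMA}, condition \eqref{eq:upper} holds with $\psi=\psi^--C$.

Condition \eqref{eq:upper} was used by Di Nezza and Lu \cite{DnL17}, and by Dang \cite{Dan22} in big classes, to prove \emph{continuity}. For smoothness, \cite{DnL17} requires a decomposition as in \eqref{eq:CMA}. Two recent results are closest to ours. Guyett and Mc Gowan \cite{GM26} proved regularity in arbitrary big classes on K\"ahler manifolds, for $L^p$ densities that are positive and H\"older on a Zariski open set. They need either such a decomposition or a weighted lower bound for the Laplacian of the log-density, and each of these implies \eqref{eq:upper}. Li, Wang and Zheng \cite{LWZ26} proved a $C^{2,\alpha}$ estimate in K\"ahler classes for densities that are positive and $C^\alpha$ on all of $X$. Theorem \ref{thm:main} contains both regularity statements.

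For non-closed forms the decomposition cannot be replaced by \eqref{eq:upper}, as we show below. Semipositivity, however, is not needed.

\begin{theorem}\label{thm:herm}
Let $\omega$ be Hermitian and $\theta$ any big form. Let $\varphi\in\PSH(X,\theta)$ have minimal singularities and solve \eqref{eq:CMA} in $X\setminus D$. Assume that $\psi^\pm$ are quasi-psh and smooth in $\Omega$, and that $f(x,t)=\lambda t+f_0(x,e^t)$ with $\lambda\in\R$ and $f_0\in C^\infty(X\times\R)$. Then $\varphi$ is smooth in $\Omega\setminus D$.
\end{theorem}

When $\varphi$ is bounded, every smooth $f$ has this form on the range of $\varphi$. Theorem \ref{thm:herm} therefore contains the main theorem of \cite{BLZ26}.

Di Nezza and Lu asked whether the solution is smooth off a divisor as soon as the density is smooth and positive there \cite[Question 22]{DGZ16}. Theorem \ref{thm:main} gives a positive answer under polynomial growth. For $L^p$ densities no growth condition is needed.

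\begin{theorem}\label{thm:Lp}
Let $\omega$ be K\"ahler and let $E\subsetneq X$ be analytic. Let $F\in L^p(X)$, $p>1$, be smooth and positive in $X\setminus E$. Then every bounded $\omega$-psh solution of $(\omega+dd^c\varphi)^n=F\omega^n$ is smooth in $X\setminus E$.
\end{theorem}

The next result shows that these hypotheses are needed.

\begin{theorem}\label{thm:ex}\leavevmode
\begin{enumerate}
\item Every compact K\"ahler manifold $(X,\omega)$ of dimension $n\ge2$ carries a continuous $\omega$-psh function with the following properties. Its density lies in $L^p$ for all $p<\infty$ and is smooth and positive outside a real circle, but the function is not $C^2$ outside that circle.
\item On $\mathbb P^n$, $n\geq2$, there is a full mass potential whose density is smooth and positive in $\C^n$ and which is not $C^2$ in $\C^n$.
\item Every compact complex manifold of dimension $n\geq3$ carries a Hermitian metric $\theta$ and a continuous $\theta$-psh function with the following properties. Its density is bounded on $X$, and is smooth and positive near a point where the function is not $C^1$.
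\end{enumerate}
\end{theorem}

We do not know whether Theorem \ref{thm:main} holds for non-closed forms on surfaces.

Here is the idea behind Theorem \ref{thm:main}, for $\theta=\omega$ and a bounded density. Let $P_\e$ be the largest function below $\varphi$ with $\omega+dd^cP_\e\geq\e\omega$. The main estimate is
\[
(\omega+dd^cP_\e)^n\leq C\omega^n,\qquad C\text{ independent of }\e .
\]
It follows from a Schwarz lemma and the concavity of $\e\mapsto P_\e$, and the equation for $\varphi$ is never differentiated. On $\{P_\e<\varphi\}$ the form $\omega+dd^cP_\e$ has an eigenvalue equal to $\e$. In $U$, where the density is positive, the comparison principle then forces $\varphi-P_\e=O(\e^N)$ for every $N$. This gives $C^{1,\beta}$ regularity, and a local theorem of Li, Li and Zhang \cite{LLZ18} concludes.

The decay of $\varphi-P_\e$ plays the role of Caffarelli's strict convexity theorem \cite{Caf90}. The main estimate is a complex counterpart of the fact that convex envelopes of supersolutions are supersolutions \cite{ALL97}. Our auxiliary equations are of the type used by Berman \cite{Ber19}. The strategy of reaching the threshold of \cite{LLZ18} by interpolation is also used in \cite{LWZ26}.

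\medskip
\noindent{\bf Organization of the article.} Section \ref{sec:prelim} collects the tools. Theorem \ref{thm:main} is proved in Section \ref{sec:kahler}, Theorem \ref{thm:herm} in Section \ref{sec:herm}, and Theorem \ref{thm:Lp} in Section \ref{sec:Lp}. Section \ref{sec:ex} contains the examples.

\section{Preliminaries}\label{sec:prelim}

We write $dd^c=i\partial\bar\partial$ and $\theta_u=\theta+dd^cu$. A $\theta$-psh function $\varphi$ has minimal singularities if every $\theta$-psh function is at most $\varphi+O(1)$.

\subsection{The Monge-Amp\`ere operator}
In this subsection $\omega$ is K\"ahler and $\theta$ is closed and big. We denote by $\MA(u)=\langle\theta_u^n\rangle$ the non-pluripolar product, and by $\mathcal E(X,\theta)$ the class of full mass potentials. We use the following standard facts \cite{BEGZ10,DDL18,DDL23}. The product is multilinear, hence increasing in the closed positive current, and it is local in the plurifine topology. It satisfies
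\begin{equation}\label{eq:max}
\MA(\max(u,v))\geq{\bf 1}_{\{u>v\}}\MA(u)+{\bf 1}_{\{u\leq v\}}\MA(v).
\end{equation}
Less singular potentials have at least as much mass. Finally, if $\varphi\in\mathcal E(X,\theta)$, $v\in\PSH(X,\theta)$ and $v\leq\varphi$ almost everywhere for $\MA(\varphi)$, then $v\leq\varphi$.

\begin{lemma}\label{lem:dom}
Let $\varphi\in\mathcal E(X,\theta)$, $v\in\PSH(X,\theta)$ and $k>0$. If $\MA(v)\geq e^{k(v-\varphi)}\MA(\varphi)$ on $\{v>\varphi\}$, then $v\leq\varphi$.
\end{lemma}

\begin{proof}
By \eqref{eq:max}, $u=\max(v,\varphi)$ satisfies $\MA(u)\geq e^{k(u-\varphi)}\MA(\varphi)$. The measures $\MA(u)$ and $\MA(\varphi)$ have the same mass, so $u=\varphi$ almost everywhere for $\MA(\varphi)$.
\end{proof}

The next lemma is a form of the relative estimates of \cite{DnL17,Dan22}. It is obvious if $\varphi$ has minimal singularities.

\begin{lemma}\label{lem:barrier}
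In the setting of Theorem \ref{thm:main}, there are $c>0$ and a quasi-psh function $\rho\leq\varphi$, locally bounded in $U$, such that $\theta_\rho\geq c\,\omega$.
\end{lemma}

\begin{proof}
By \cite{Bou04} there is $\rho_0\leq0$ with analytic singularities, smooth on the ample locus, such that $\theta_{\rho_0}\geq2c\,\omega$. Let $V_\theta$ be the largest nonpositive $\theta$-psh function. By \cite[Theorem 1.1]{DDL18}, the functions $t\varphi$ and $tV_\theta$ have the same multiplier ideals for all $t>0$. Locally $\rho_0=c'\log\sum|h_l|^2+O(1)\leq V_\theta$ with $h_l$ holomorphic. For $m\in\mathbb N$ and $t=m/c'$, the products of $m$ of the $h_l$ therefore lie in these ideals. Hence $e^{\rho_0-\varphi}\in L^t(X)$ for all $t<\infty$.

Fix $k$ with $dd^c\psi\geq-kc\,\omega$. By \cite{Kol98} there are a bounded $c\omega$-psh function $v$ and a constant $A>0$ with $(c\omega+dd^cv)^n=Ae^{k(\rho_0-\varphi)}\omega^n$. We normalize $v\le 0$. Then $u=\rho_0+\psi/k+v$ satisfies
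\[
\MA(u)\geq Ae^{k(u-\varphi)}e^{-\psi}\omega^n\geq Ae^{k(u-\varphi)}\MA(\varphi).
\]
Lemma \ref{lem:dom} gives $u\leq\varphi+C$. We take $\rho=\rho_0+\psi/k-C'$ with $C'$ large.
\end{proof}

\subsection{A local regularity criterion}

\begin{theorem}[{\cite[Theorem 1.2]{LLZ18}}]\label{thm:LLZ}
For $0<\alpha<1$ there is $\beta_0(n,\alpha)<1$ with the following property. Let $u$ be a psh weak solution of $\det(u_{i\bar j})=F$ in a domain of $\C^n$, where $F>0$ is $C^\alpha$. If $u\in C^{1,\beta}$ for some $\beta>\beta_0$, then $u\in C^{2,\alpha}_{\rm loc}$.
\end{theorem}

\begin{lemma}\label{lem:interp}
Let $u$ be bounded on an open set, and let $\gamma>\eta>0$. Assume that for all small $\delta>0$ there is $u_\delta$ with $|u_\delta-u|\leq C\delta^\gamma$ and $|\Delta_\omega u_\delta|\leq C\delta^{-\eta}$. Then $u\in C^{1,\beta}_{\rm loc}$ for $0<\beta<(\gamma-\eta)/(\gamma+\eta)$.
\end{lemma}

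\begin{proof}
For $\beta<\beta'<1$, linear elliptic estimates give $\|u_\delta\|_{C^{1,\beta'}}\leq C\delta^{-\eta}$ on compact subsets. By interpolation,
\[
\|u_\delta-u_{\delta/2}\|_{C^{1,\beta}}\leq C\delta^{(\gamma(\beta'-\beta)-\eta(1+\beta))/(1+\beta')}.
\]
The exponent is positive for $\beta'$ close to $1$, and we sum over dyadic $\delta$.
\end{proof}

\section{The K\"ahler case}\label{sec:kahler}

We work in the setting of Theorem \ref{thm:main}, with $f$ continuous. After rescaling $\omega$, we may assume that the function $\rho$ of Lemma \ref{lem:barrier} satisfies $\theta_\rho\geq\omega$.

\subsection{Strictly positive envelopes}
For $0\leq\e\leq1$, let $P_\e$ be the largest quasi-psh function on $X$ such that $P_\e\leq\varphi$ and $\theta_{P_\e}\geq\e\omega$. Then $\rho\leq P_\e\leq P_0=\varphi$. Convex combinations of candidates are candidates, so $\e\mapsto P_\e(x)$ is concave. It follows that in $U$
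\[
w_\e:=\frac{\varphi-P_\e}{\e}
\]
is nondecreasing in $\e$, and $0\leq w_\e\leq\varphi-\rho$. In particular the $w_\e$ are locally uniformly bounded in $U$.

\begin{lemma}\label{lem:slope}
Let $0<\e\leq1/2$, $M>0$ and $k\geq M/\e$. Let $v$ be quasi-psh on $X$ with $\theta_v\geq(\e-M/k)\omega$. If $\MA(v)\geq e^{k(v-\varphi)}\MA(\varphi)$ on $\{v>\varphi\}$, then
\[
k(v-P_\e)\leq2Mw_{2\e}\quad\text{in }U.
\]
\end{lemma}

\begin{proof}
Lemma \ref{lem:dom} gives $v\leq\varphi$, hence $v\leq P_{\e-M/k}$. By concavity,
\[
\frac kM\,(P_{\e-M/k}-P_\e)\leq\frac{P_\e-P_{2\e}}{\e}\leq2w_{2\e}.\qedhere
\]
\end{proof}

\subsection{A local regularization}
Fix finitely many coordinate balls $B_l'\Subset B_l''\Subset B_l$, each relatively compact in a chart, such that the $B'_l$ cover $X$.

\begin{prop}\label{prop:reg}
There is a constant $A\geq1$, depending only on $\omega$ and these balls, with the following property. Let $0<\e\leq1$ and $k\geq2A/\e$, and let $P$ be quasi-psh on $X$ with $\theta_P\geq\e\omega$. Then there are quasi-psh functions $S_l$ on $B_l$ such that
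\begin{enumerate}
\item[(a)] $\theta_{S_l}\geq(\e-A/k)\omega$ and $S_l\geq P+\frac nk\log\e$;
\item[(b)] $\MA(S_l)\geq e^{k(S_l-P)}\omega^n$, with equality on open sets where $P$ is locally bounded;
\item[(c)] $S_l\leq S_m+A/k$ on $B''_l\cap B''_m$.
\end{enumerate}
\end{prop}

\begin{proof}
We identify $B=B_l$ with the unit ball. Near $\bar B$ we mollify a potential of the closed positive current $\theta_P-\e\omega$. This gives smooth functions $P^j\searrow P$ on $\bar B$ with $\theta_{P^j}\geq\e\omega$.

We use a theorem of Cheng and Yau \cite{CY80}. For $H\in C^\infty(\bar B)$, the equation $\det(\Sigma_{i\bar j})=e^{\Sigma+H}$ has a smooth solution in $B$ such that $\Sigma+(n+1)\log(1-|z|^2)$ is bounded and $dd^c\Sigma$ is uniformly equivalent to the Bergman metric. Since $\theta$ has a potential near $\bar B$, we obtain smooth functions $S^j$, tending to $+\infty$ at $\partial B$, with
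\[
G_j:=\theta_{S^j}>0,\qquad G_j^n=e^{k(S^j-P^j)}\omega^n .
\]
The differences $S^{j+1}-S^j$ are bounded, so the Omori--Yau maximum principle gives $S^{j+1}\leq S^j$. We set $S_l=\lim_j S^j$.

\smallskip
\emph{Proof of} (a). At a minimum point of $S^j-P^j$ we have $G_j\geq\e\omega$. Hence $S^j\geq P^j+\frac nk\log\e$ in $B$.

The least eigenvalue of $G=G_j$ with respect to $\omega$ tends to $+\infty$ at $\partial B$. It therefore attains its minimum $\lambda$ at some $x\in B$. After a linear change of coordinates, at $x$ the form $\omega$ is the identity and $G$ is diagonal with $G_{1\bar1}=\lambda$. The function $\log|dz_1|^2_G-\log|dz_1|^2_\omega$ is at most $-\log\lambda$, with equality at $x$. Since $G$ is K\"ahler, the Bochner formula gives at $x$, as in the Chern--Lu inequality,
\[
\frac{\Ric(G)_{1\bar1}}{\lambda}\leq\Delta_G\log|dz_1|_G^2\leq\Delta_G\log|dz_1|^2_\omega\leq\frac C\lambda .
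\]
On the other hand,
\[
\Ric(G)=\Ric(\omega)+k\theta_{P^j}-kG\geq(k\e-C)\omega-kG.
\]
Thus $\lambda\geq\e-2C/k$, and (a) follows as $j\to\infty$.

\smallskip
\emph{Proof of} (b). For $j\geq i$ we have $\MA(S^j)\geq\nu_i:=e^{k(S_l-P^i)}\omega^n$. Let $\vartheta$ be a potential of $\theta$ near $\bar B$, and let $t>0$. By \eqref{eq:max},
\[
(dd^c\max(\vartheta+S^j,-t))^n\geq{\bf 1}_{\{\vartheta+S_l>-t\}}\nu_i .
\]
We let $j$, then $t$, then $i$ tend to infinity, and obtain the inequality in (b). Where $P$ is locally bounded, so is $S_l$, and equality follows from the Bedford--Taylor monotone convergence theorem.

\smallskip
\emph{Proof of} (c). We mark with a tilde the objects attached to $B_m$. Let $V\Subset B_l\cap B_m$ be a coordinate ball with defining function $d=r^2-|z|^2\leq1$, and put $\chi=-2n\log d$. Fix $j$. By Dini's argument, $P^i\leq\tilde P^j+1/k$ on $\bar V$ for large $i$.

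The function $k(S^i-\tilde S^j)-\chi$ attains its maximum in $V$. Since $k\tilde G_j\geq\omega$, at that point
\[
G_i\leq\tilde G_j+k^{-1}dd^c\chi\leq(1+Cd^{-2})\tilde G_j .
\]
Taking determinants, we get $k(S^i-\tilde S^j)-\chi\leq C$ at that point, hence throughout $V$. We let $i\to\infty$ and then $j\to\infty$. Covering $\overline{B_l''}\cap\overline{B''_m}$ by finitely many balls $\frac12V$ gives (c).
\end{proof}

\subsection{The Monge-Amp\`ere measure of the envelopes}
From now on $0<\e\leq1/2$, and $S_l$ is the function given by Proposition \ref{prop:reg} for $P=P_\e$. The constants below do not depend on $\e$ or $k$, and $k$ is large in terms of $\e$. The next proposition is the only place where \eqref{eq:upper} is used, apart from Lemma \ref{lem:barrier}.

\begin{prop}\label{prop:key}
There is a constant $C$ such that
\begin{equation}\label{eq:key}
k(S_l-P_\e)\leq C(1+w_{2\e})-\psi\quad\text{in }B'_l\cap U .
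\end{equation}
Consequently, for every compact $K\subset U$ we have $\MA(P_\e)\leq C_K\,\omega^n$ on $K$.
\end{prop}

\begin{proof}
We glue the $S_l$ by Richberg's method. Choose smooth functions $\chi_l\geq0$ with $\chi_l=0$ on $B'_l$ and $\chi_l=A+1$ near $\partial B''_l$. Set
\[
v_l=S_l+\frac{\psi-\chi_l-n\log2}{k},\qquad v(x)=\max\{v_l(x):x\in B''_l\}.
\]
Let $x\in\partial B''_l$, and choose $m$ with $x\in B'_m$. By (c), $v_l\leq v_m$ in $B''_l$ near $x$. Hence $v$ is locally a maximum of a fixed family of the $v_l$, and it is quasi-psh on $X$.

We have $\theta_{v_l}\geq\theta_{S_l}-\frac Ck\omega$. By (a), this gives $\theta_{v_l}\geq(\e-M/k)\omega$ with $M=A+C$, and also $\theta_{v_l}\geq\frac12\theta_{S_l}$ for large $k$. Using (b), the inequality $P_\e\leq\varphi$ and \eqref{eq:upper}, we get
\[
\MA(v_l)\geq2^{-n}e^{k(S_l-P_\e)}\omega^n\geq e^{k(v_l-P_\e)}e^{-\psi}\omega^n\geq e^{k(v_l-\varphi)}\MA(\varphi).
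\]
By \eqref{eq:max} the same inequality holds for $v$. Lemma \ref{lem:slope} now gives \eqref{eq:key}.

By (a) and \eqref{eq:key}, $S_l\to P_\e$ locally uniformly in $B'_l\cap U$ as $k\to\infty$. So $\MA(S_l)=e^{k(S_l-P_\e)}\omega^n$ converges weakly to $\MA(P_\e)$ there, and the second assertion follows.
\end{proof}

\begin{coro}\label{cor:key}
On compact subsets of $U$ we have $|\Delta_\omega P_\e|\leq C\e^{1-n}$. The functions $P_\e$ and $\varphi$ are continuous in $U$. For $0<t<1$,
\begin{equation}\label{eq:degenerate}
(\theta_{P_\e}-t\e\omega)^n\leq(1-t)\MA(P_\e)\quad\text{on }U\cap\{P_\e<\varphi\}.
\end{equation}
\end{coro}

\begin{proof}
Put $g=\theta_{P_\e}-\e\omega\geq0$. The bound on the Laplacian follows from
\[
n\e^{n-1}g\wedge\omega^{n-1}\leq(g+\e\omega)^n\leq C\omega^n.
\]
So $P_\e$ is continuous in $U$, and so is its locally uniform limit $\varphi$. On the open set $U\cap\{P_\e<\varphi\}$, the usual balayage argument gives $g^n=0$. Every other term in the expansion of $(g+(1-t)\e\omega)^n$ contains a factor $1-t$. This proves \eqref{eq:degenerate}.
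\end{proof}

In particular $F:=e^{f(\cdot,\varphi)}$ is continuous and positive in $U$. We can now sharpen the constant in Proposition \ref{prop:key}.

\begin{prop}\label{prop:sharp}
Let $x\in U$ and $\kappa>0$. There are a ball $V\Subset U$ centered at $x$ and a constant $C$ such that, for all $\e$,
\[
\MA(P_\e)\leq\exp\Big(2\kappa+C\sup_Vw_{2\e}\Big)\MA(\varphi)\quad\text{in }V.
\]
\end{prop}

\begin{proof}
Choose $l$ and concentric balls $V\Subset V'\Subset B'_l\cap U$ around $x$ such that $\log F$ oscillates by at most $\kappa$ on $V'$. By \eqref{eq:key}, $k(S_l-P_\e)\leq C_1$ on $V'$. Fix a smooth function $h\geq\sup_{V'}\log F$ on $\overline{V'}$, with equality on $V$, such that $h\geq C_1$ near $\partial V'$. Put $v'=S_l-(h+\kappa)/k$, and
\[
v=\max(v',P_\e)\ \text{ in }V',\qquad v=P_\e\ \text{ in }X\setminus V'.
\]
Since $v'\le P_\e$ near $\partial V'$, the function $v$ is quasi-psh on $X$. It satisfies $\theta_v\geq(\e-M/k)\omega$, with $M$ independent of $\e$ and $k$.

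For large $k$ we have $\theta_{v'}\geq e^{-\kappa/n}\theta_{S_l}$. Hence in $V'$
\[
\MA(v')\geq e^{k(v'-P_\e)}e^h\omega^n\geq e^{k(v'-\varphi)}\MA(\varphi).
\]
Since $\{v>\varphi\}\subset V'\cap\{v'>P_\e\}$, Lemma \ref{lem:slope} applies. It yields
\[
k(S_l-P_\e)\leq\log F+2\kappa+2Mw_{2\e}\quad\text{in }V.
\]
We conclude by letting $k\to\infty$ as before.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Fix compact sets $K\subset K'\subset U$, with $K$ contained in the interior of $K'$. There is $b>0$ with the following property. Each $x\in K$ has a coordinate ball $x\in B_x\subset K'$ and a smooth function $q\geq0$ on $\bar B_x$ such that
\[
q(x)=0,\qquad dd^cq\leq\omega,\qquad q\geq b\ \text{ on }\partial B_x .
\]

\begin{lemma}\label{lem:decay}
Let $\e\leq1/(2n)$, and assume that $\MA(P_\e)\leq\Gamma\,\MA(\varphi)$ on $K'$. Let $0<t<a<1$ satisfy
\[
(1-t)\Gamma<1-\frac a2,\qquad(1-a)\sup_{K'}w_\e\leq(a-t)b .
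\]
Then $w_\e\leq a\,w_{2n\e}$ on $K$.
\end{lemma}

\begin{proof}
Fix $x\in K$, and consider on $\bar B_x$ the function
\[
v=\Big(1-\frac a{2n}\Big)\varphi+\frac a{2n}P_{2n\e}-(a-t)\e q .
\]
We have $\theta_v-t\e\omega\geq(1-\frac a{2n})\theta_\varphi$. Therefore
\[
(\theta_v-t\e\omega)^n\geq\Big(1-\frac a2\Big)\MA(\varphi).
\]
Moreover,
\[
v-P_\e=\e\big(w_\e-a\,w_{2n\e}-(a-t)q\big).
\]
Since $w_{2n\e}\geq w_\e$, this is nonpositive on $\partial B_x$. The open set $W=B_x\cap\{v>P_\e\}$ is contained in $\{P_\e<\varphi\}$. The Bedford--Taylor comparison principle for the closed form $\theta-t\e\omega$, combined with \eqref{eq:degenerate}, gives
\[
\Big(1-\frac a2\Big)\int_W\MA(\varphi)\leq\int_W(\theta_{P_\e}-t\e\omega)^n\leq(1-t)\Gamma\int_W\MA(\varphi).
\]
Since $F>0$, the set $W$ is empty. Evaluating $v-P_\e$ at $x$ proves the lemma.
\end{proof}

We apply the lemma twice. First, Proposition \ref{prop:key} and the positivity of $F$ provide a constant $\Gamma\geq1$ that works for all $\e$. We take $t=1-1/(2\Gamma)$, and $a<1$ close to $1$ and independent of $\e$. Iterating the inequality $w_\e\leq a\,w_{2n\e}$, we find that $w_\e\to0$ uniformly on $K$. As $K$ is arbitrary, $w_\e\to0$ locally uniformly in $U$.

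Second, let $a\in(0,1)$ be arbitrary and take $t=3a/4$. Choose $\Gamma>1$ with $(1-t)\Gamma<1-a/2$. By the first step and Proposition \ref{prop:sharp}, all the hypotheses of Lemma \ref{lem:decay} hold for small $\e$. Since $a$ is arbitrarily small, iteration gives
\[
0\leq\varphi-P_\e\leq C_N\,\e^N\quad\text{on }K,\quad\text{for every }N.
\]
Together with Corollary \ref{cor:key} and Lemma \ref{lem:interp}, this proves (1).

If $f$ is locally $C^\alpha$, then so is $F$, by (1). Theorem \ref{thm:LLZ}, applied to local potentials of $\theta_\varphi$, gives (2). The equation is then elliptic, and (3) follows from Schauder theory. \qed

\section{The Hermitian case}\label{sec:herm}

We follow the scheme of \cite{BLZ26}: we solve auxiliary equations, bound their Laplacians, and identify the limit by domination. The new point is that we make $\theta$ positive by changing it only near $D$. This creates large torsion, but in the Laplacian estimate the torsion is always divided by the largest eigenvalue.

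We use the following domination principle (see \cite{GL22} and \cite[Proposition 2.2]{BLZ26}). Let $\eta$ be a smooth form such that $\eta+dd^cr$ is a Hermitian metric for some smooth $r$. If $u,v$ are bounded and $\eta$-psh, and $c<1$, then
\begin{equation}\label{eq:hdom}
\eta_u^n\leq c\,\eta_v^n\ \text{ on }\{u<v\}\quad\Longrightarrow\quad u\geq v .
\end{equation}

\subsection{Auxiliary equations}
The function $s=e^\varphi$ is bounded and quasi-psh. By the chain rule and the Cauchy--Schwarz inequality, $f_0(\cdot,s)+M(s+s^2)$ is quasi-psh for large $M$. So \eqref{eq:CMA} can be written
\[
\theta_\varphi^n=e^{a-b}\omega^n\quad\text{in }X\setminus D,
\]
where $a,b\leq-1$ are quasi-psh and $b$ is locally bounded in $\Omega\setminus D$. After a conformal change of $\omega$, absorbed in $f_0$, we may assume that $dd^c\omega^{n-1}=0$ (Gauduchon's theorem) and that $\theta_\rho\geq4\omega$. We normalize $\rho\leq\min(\varphi,-1)$.

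Analytic singularities means here that $\rho$ is smooth off $D$, and that locally $\rho=c\log\sum|h_l|^2+O(1)$ with $h_l$ holomorphic. A partition of unity gives a smooth function $\sigma\geq0$ on $X$ with $\rho=c\log\sigma+O(1)$. Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Choose $M'>0$ with $\theta+M'\omega\geq\omega$, and set
\[
\theta_j=\theta+M'\chi(e^j\sigma)\,\omega .
\]
These forms are uniformly bounded and decreasing in $j$. On any compact subset of $X\setminus D$ they equal $\theta$ for large $j$. In a fixed finite atlas, their derivatives of order at most two are bounded by $C\sigma^{-2}$, uniformly in $j$. If $r_j$ is a regularized maximum of $\rho$ and a sufficiently negative constant, then $r_j$ is smooth and $\theta_j+dd^cr_j\geq\omega$.

By \cite{Dem92} there are smooth functions $a_i\searrow a$, $b_j\searrow b$ and $\varphi_j\searrow\varphi$ whose complex Hessians are uniformly bounded from below. We may assume that $a_i,b_j\leq0$. Fix $k\geq1$ with $dd^cb_j\geq-k\omega$ for all $j$, and put $\Psi_j=b_j+k\varphi_j$. By Cherrier's theorem \cite{Che87}, there is a smooth function $u=u_{i,j}$ with
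\begin{equation}\label{eq:aux}
g:=\theta_j+dd^cu>0,\qquad g^n=e^{ku+a_i-\Psi_j}\omega^n .
\end{equation}

\subsection{A priori estimates}

\begin{prop}\label{prop:herm}
There is a constant $C$, independent of $i$ and $j$, such that
\[
u\leq C,\qquad \Tr_\omega g\leq e^{C-C(\rho+b+\varphi)}.
\]
\end{prop}

\begin{proof}
We have $\int_Xg\wedge\omega^{n-1}=\int_X\theta_j\wedge\omega^{n-1}\leq C$. The arithmetic-geometric mean inequality and Jensen's inequality give $\int_X(ku+a_i-\Psi_j)\omega^n\leq C$. Hence $\int_Xu\,\omega^n\leq C$, and so $u\leq C$ because $dd^cu\geq-C\omega$.

At a minimum point of $u-\rho-b_j/k$ we have $g\geq\omega$. There \eqref{eq:aux} gives $u-b_j/k\geq\varphi_j\geq\rho$. Thus $u\geq\rho+b_j/k$ on $X$.

Choose $\beta>0$, independent of $j$, such that $\beta\Psi_j\leq1$, $\beta\,dd^c\rho\geq-\omega$ and $\Xi:=dd^c\Psi_j+\beta^{-1}\omega\geq0$. Set
\[
v=u-\rho-b_j/k-\beta(\rho+\Psi_j)+2 .
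\]
Then, in $X\setminus D$,
\[
v\geq1-\beta\rho,\qquad v\geq-\beta\Psi_j,\qquad dd^cv\leq g-\omega-\beta\,\Xi .
\]
In particular, the derivatives of $\theta_j$ of order at most two are bounded by $e^{Nv}$, for a uniform $N$.

Let $\lambda_1$ be the largest eigenvalue of $g$ with respect to $\omega$, and consider
\[
H=\log\lambda_1-Av-\log v ,
\]
where $A\geq\max(N,1/\beta)$ will be fixed below. The use of a concave function of $v$ goes back to \cite{TW10}; see also \cite{GL23,BLZ26}. The maximum of $H$ is attained at some $x\notin D$. After a linear change of coordinates, at $x$ the form $\omega$ is the identity and $g$ is diagonal, with entries $\lambda_1\geq\dots\geq\lambda_n$. We may replace $\lambda_1$ by $g_{1\bar1}/\omega_{1\bar1}$ in $H$ without losing the local maximum at $x$.

If $\lambda_1\leq(A+1)ve^{Nv}$ at $x$, then $H(x)\leq\log(A+1)$. Assume the contrary. We compute at $x$, with constants independent of $A$. We have
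\[
g_{1\bar1p\bar p}=g_{p\bar p1\bar1}+O(e^{Nv}),\qquad g_{p\bar11}=g_{1\bar1p}+O(e^{Nv}),
\]
and
\[
\sum_p\frac{g_{p\bar p1\bar1}}{\lambda_p}\geq(\log\det g)_{1\bar1}+\sum_p\frac{|g_{p\bar11}|^2}{\lambda_p\lambda_1}.
\]
It follows that
\[
\Delta_g\log g_{1\bar1}\geq\frac{(\log\det g)_{1\bar1}}{\lambda_1}-\frac{Ce^{Nv}}{\lambda_1}\sum_p\frac{1+|(\log g_{1\bar1})_p|}{\lambda_p}.
\]
By \eqref{eq:aux}, $(\log\det g)_{1\bar1}\geq-C-\Xi_{1\bar1}$. Since $x$ is a critical point, $|(\log g_{1\bar1})_p|\leq C+(A+1)|v_p|$. The assumption on $\lambda_1$ and the Cauchy--Schwarz inequality then give
\[
\Delta_g\log\frac{g_{1\bar1}}{\omega_{1\bar1}}\geq-C\,\Tr_g\omega-\Tr_g\Xi-\frac{|\partial v|_g^2}{v^2}.
\]
On the other hand,
\[
-\Delta_g(Av+\log v)\geq A\,\Tr_g\omega+A\beta\,\Tr_g\Xi-n(A+1)+\frac{|\partial v|_g^2}{v^2}.
\]
We add these two inequalities and fix $A\geq C+1$. This gives $\Tr_g\omega\leq n(A+1)$ at $x$. Therefore
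\[
\lambda_1\leq C'\,\frac{g^n}{\omega^n}\leq C''e^{-\Psi_j}\leq C''e^{Av}\quad\text{at }x.
\]
In both cases $H$ is uniformly bounded from above. The proposition follows, since $v\leq C-C(\rho+b+\varphi)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:herm}}
By the maximum principle, $u_{i,j}$ is increasing in $i$ and decreasing in $j$. As $i\to\infty$ it converges almost everywhere to a bounded $\theta_j$-psh function $u_j$, and
\[
(\theta_j+dd^cu_j)^n=e^{ku_j+a-\Psi_j}\omega^n\leq e^{k(u_j-\varphi)}e^{a-b}\omega^n .
\]
For $\delta>0$, we apply \eqref{eq:hdom} to $u_j+\delta$ and $\max(\varphi,u_j)$, with $c=e^{-k\delta}$. Letting $\delta\to0$, we get $u_j\geq\varphi$. Hence $u_j$ decreases to a $\theta$-psh function $u$ with $\varphi\leq u\leq\varphi+C$, and
\[
\theta_u^n=e^{k(u-\varphi)}\theta_\varphi^n\quad\text{in }X\setminus D .
\]

We claim that $u=\varphi$. Given $\delta>0$, take $t>0$ so small that $(1-t)^ne^{k\delta}>1$, and put
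\[
w=(1-t)u+t(1+\beta)\rho-\delta .
\]
This function is $\theta$-psh, and $w-\varphi\leq C+t\beta\rho$. So $W=\{w>\varphi\}$ is relatively compact in $X\setminus D$. On $W$ we have $u>\varphi+\delta$, hence $\theta_w^n\geq(1-t)^ne^{k\delta}\theta_\varphi^n$.

Choose $j$ and then $m$ so large that $\theta_j=\theta$ and $\tilde\varphi:=\max(\varphi,r_j-m)=\varphi$ near $\overline W$. Applying \eqref{eq:hdom} to the bounded $\theta_j$-psh functions $\tilde\varphi$ and $\max(w,\tilde\varphi)$ shows that $W$ is empty. Letting $t\to0$ and then $\delta\to0$ proves the claim.

By Proposition \ref{prop:herm}, $\Delta_\omega\varphi$ is locally bounded in $\Omega\setminus D$. There $\varphi\in W^{2,p}_{\rm loc}$ for all $p<\infty$, the right-hand side of \eqref{eq:CMA} is positive and $C^1$, and $\theta_\varphi$ is locally comparable to $\omega$. Thus $\varphi$ is a strong solution, hence a viscosity solution, of a concave uniformly elliptic equation with H\"older coefficients. The Evans--Krylov--Caffarelli theorem, used as in \cite{Wan12,TWWY15}, gives $\varphi\in C^{2,\alpha}_{\rm loc}$ for some $\alpha>0$. Schauder theory then gives smoothness. \qed

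\section{Densities smooth outside an analytic set}\label{sec:Lp}

In this section we prove Theorem \ref{thm:Lp}. As in \cite{LWZ26}, we regularize the density by the heat semigroup. For small $\delta>0$, let
\[
F_\delta=(1-\delta)e^{\delta\Delta_\omega}F+\delta .
\]
These densities are uniformly bounded in $L^p$, satisfy $\|\log F_\delta\|_{C^2(X)}\leq\delta^{-C}$, and converge to $F$ in $C^\infty_{\rm loc}(X\setminus E)$. Let $\varphi_\delta$ be the smooth solution of $\omega_\delta^n=F_\delta\omega^n$, where $\omega_\delta=\omega+dd^c\varphi_\delta$. We normalize it by $\int_X(\varphi_\delta-\varphi)\omega^n=0$ and put $T_\delta=\Tr_\omega\omega_\delta$.

\begin{lemma}\label{lem:poly}
There are $\gamma,N>0$ such that $|\varphi_\delta-\varphi|\leq C\delta^\gamma$ and $T_\delta\leq\delta^{-N}$ on $X$.
\end{lemma}

\begin{proof}
By \cite{Kol08}, the functions $\varphi$ and $\varphi_\delta$ are uniformly bounded in $C^\alpha(X)$ for some $\alpha>0$. Put $h=\varphi-\varphi_\delta$. The heat operator is self-adjoint, so
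\[
I:=\int_Xh\,(F_\delta-F)\omega^n=\int_X(e^{\delta\Delta_\omega}h-h)F\omega^n+O(\delta)\leq C\delta^{\alpha/2}.
\]
B{\l}ocki's inequality \cite{Blo03} states that $\int_X|\nabla h|^2\omega^n\leq CI^{2^{1-n}}$, where $C$ depends on the sup norms of the potentials. The Poincar\'e inequality and interpolation with $C^\alpha$ give the first estimate.

For the second we use Yau's inequality \cite{Yau78},
\begin{equation}\label{eq:yau}
\Delta_{\omega_\delta}\log T_\delta\geq\frac{\Delta_\omega\log F_\delta}{T_\delta}-B\,\Tr_{\omega_\delta}\omega ,
\end{equation}
where $B$ depends only on $\omega$. Consider a maximum point of $\log T_\delta-(B+1)\varphi_\delta$. There, either $T_\delta\leq|\Delta_\omega\log F_\delta|$, or $\Tr_{\omega_\delta}\omega\leq C$ and hence $T_\delta\leq CF_\delta$. Both bounds are polynomial in $1/\delta$, and $\varphi_\delta$ is uniformly bounded.
\end{proof}

For $x\in X\setminus E$ we define the blow-up exponent
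\[
\mu(x)=\limsup_{(y,\delta)\to(x,0)}\frac{\log T_\delta(y)}{|\log\delta|}\in[0,N].
\]

\begin{lemma}\label{lem:mp}
Let $K\subset X\setminus E$ be compact and let $a>0$. Let $v$ be smooth near $K$, with $\omega+dd^cv>0$. Then, in the interior of $K$,
\[
\mu+a(v-\varphi)\leq\max\Big\{\max_{\partial K}\big(\mu+a(v-\varphi)\big),\ a\max_K(v-\varphi)\Big\}.
\]
\end{lemma}

\begin{proof}
Let $A=a|\log\delta|$, and maximize $\log T_\delta+A(v-\varphi_\delta)$ over $K$. At an interior maximum point, \eqref{eq:yau} gives $(cA-C)\Tr_{\omega_\delta}\omega\leq nA$, with $c>0$ and $C$ independent of $\delta$. Hence $T_\delta\leq C'$ at that point, with $C'$ independent of small $\delta$. We divide by $|\log\delta|$ and let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Lp}]
We first show that $\varphi$ is smooth near $x\in X\setminus E$ if and only if $\mu(x)=0$. Suppose that $\varphi$ is smooth near $x$. We apply Lemma \ref{lem:mp} on a small ball centered at $x$, with $v=\varphi-c|z|^2$, $c$ small and $a$ large, and get $\mu(x)=0$. Conversely, suppose that $\mu(x)=0$. For every $\eta>0$ we have $T_\delta\leq\delta^{-\eta}$ for small $\delta$ in some neighborhood of $x$. For small $\eta$, Lemma \ref{lem:poly}, Lemma \ref{lem:interp} and Theorem \ref{thm:LLZ} show that $\varphi$ is $C^{2,1/2}$ near $x$, hence smooth.

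Choose $\tau$ smooth in $X\setminus E$, tending to $-\infty$ along $E$, with $\omega+dd^c\tau\geq\omega/2$. Suppose that the singular set $Z$ of $\varphi$ in $X\setminus E$ is not empty. It is relatively closed, so $\tau-\varphi$ attains its maximum $s$ over $Z$ at some $x\in Z$. For $t>0$, we apply Lemma \ref{lem:mp} with $v=\tau$, $a=N$ and
\[
K=\{s-1\leq\tau-\varphi\leq s+t\}.
\]
On $\{\tau-\varphi=s+t\}$ we have $\mu=0$, and on $\{\tau-\varphi=s-1\}$ we have $\mu\leq N$. The lemma gives $\mu(x)\leq Nt$. Since $t$ is arbitrary, $\mu(x)=0$, which contradicts $x\in Z$.
\end{proof}

\section{Examples}\label{sec:ex}

The three examples below prove Theorem \ref{thm:ex}. Write $z=(z_1,z')\in\C\times\C^{n-1}$ and $a=1-1/n$. We start from the function of \cite{Blo99},
\[
\Phi=(1+|z_1|^2)|z'|^{2a},\qquad\det(\Phi_{i\bar j})=a^n(1+|z_1|^2)^{n-2}.
\]
It is not $C^2$ along $\{z'=0\}$. Off that line, $h(\log\Phi)$ is strictly psh whenever $h',h''>0$.

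Let $B=\{|z|^2<3/2\}$. Put $y(t)=e^{-1/t}$ for $t>0$ and $y(t)=0$ for $t\leq0$. This function is convex and nondecreasing for $t\leq1/2$. Bounded potentials put no mass on analytic sets, so densities can be computed off the singular locus.

\begin{example}[Densities in every $L^p$]
Let $t=|z_1|^2-1$ and $y=y(t)$. In $B$ we set
\[
R=(\Phi^{1/a}+y^2)^{1/2},\qquad u=R^{2a}.
\]
Since $2a\geq1$, $u$ is a convex nondecreasing function of the psh functions $\Phi^{1/(2a)}$ and $y$. So it is psh. It is smooth off the disc $Z=\{t\leq0,\ z'=0\}$. It is strictly psh where $z'\neq0$, because $\Phi^{1/(2a)}$ is. It is also strictly psh where $z'=0$ and $t>0$, since there its Hessian is diagonal with positive entries. Finally $u=\Phi$ on $\{t<0\}$. So the density of $u$ is smooth and positive off the circle $\{t=0,\ z'=0\}$.

For $t>0$ we have
\[
u_{1\bar1}\leq CR^{2a-2}(R^2+t^{-4}y^2),\qquad u_{j\bar j}\leq CR^{2a-2}\quad(j\geq2).
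\]
Hadamard's inequality gives $\det(u_{i\bar j})\leq C(1+t^{-4}y^2/R^2)$. For $p\geq1$ we have $(y/R)^{2p}\leq y/|z'|$. Since $t^{-4p}y$ is bounded and $1/|z'|$ is integrable, the density lies in $L^p$.

Now let $(X,\omega)$ be K\"ahler. In suitably rescaled coordinates, $\omega$ has a potential $\vartheta=r^2(|z|^2+O(r))$ on $\bar B$, with $r$ small. For small $\eta>0$, let $\tilde u$ be a regularized maximum of $\eta u+\frac54r^2$ and $\vartheta$. It equals the first function near $Z$ and the second near $\partial B$. The function $\tilde u-\vartheta$, extended by zero, proves (1).
\end{example}

\begin{example}[An $L^1$ density, smooth off a hyperplane]
Let $\ell=\log(1+|z|^2)$, and let $\omega=dd^c\ell$ be the Fubini--Study form. Choose a smooth function $h$ with $h''>0$, $0<h'<1$, and $h(s)=e^s$ for $s\leq-1$. In $\C^n$ we set
\[
u_0=\tfrac12h(\log\Phi),\qquad u_j=\big(1-\tfrac1j\big)\ell+\tfrac1j\log|z'|^2-j\quad(j\geq2),\qquad u_\infty=\log\sum_{j\geq2}e^{u_j}.
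\]
The functions $u_0$ and $u_\infty$ are psh and at most $\ell+C$. Both are smooth and strictly psh off $\{z'=0\}$, and $u_\infty$ tends to $-\infty$ along that line. A regularized maximum $u$ of $u_0$ and $u_\infty$ therefore equals $\Phi/2$ near the line. Its density is smooth and positive in $\C^n$.

The function $\varphi=u-\ell$ extends to an $\omega$-psh function on $\mathbb P^n$. It lies above $u_j-\ell$, whose non-pluripolar mass is at least $(1-1/j)^n\int\omega^n$. By monotonicity of masses, $\varphi$ has full mass. This proves (2).
\end{example}

\begin{example}[Non-closed forms]
Let $n\geq3$ and write $z=(z_1,z'',z_n)$. Let $t=|z_1|^2+|z''|^2-1$ and $y=y(t)$. In $B$ we set
\[
u=\big((1+|z_1|^2)^2|z_n|^2+y^2\big)^{1/2},\qquad\alpha=\chi(t)\,dd^c|z''|^2 .
\]
Here $\chi\geq0$ is smooth, $\chi(-1)>0$, and $\chi(t)=0$ for $t\geq-1/2$. As above, $u$ is psh and smooth off $Z=\{t\leq0,\ z_n=0\}$. It is not $C^1$ at the origin.

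On $\{t<0\}$ we have $u=(1+|z_1|^2)|z_n|$, so the determinant of $\alpha+dd^cu$ equals $\chi^{n-2}/4$. On $\{t>0\}$ we have $\alpha=0$, $u_{n\bar n}\leq C/u$, and $u_{j\bar j}\leq C(u+t^{-4}y)$ for $j<n$. Since $y\leq u$, the determinant there is at most
\[
C\big(u^{n-2}+t^{-4(n-1)}y^{n-2}\big),
\]
which is bounded because $n\geq3$.

We view $B$ as a coordinate ball in a compact Hermitian manifold $(X,\omega)$. Let $\eta\geq0$ be a cutoff supported in $B$ and equal to $1$ near the closure of a neighborhood $V$ of $Z$. Let $\eta'\geq0$ be smooth on $X$, vanishing near $Z$ and equal to $1$ outside $V$. Put
\[
\varphi=\eta\,(u-|z|^2),\qquad\theta=\eta\,(dd^c|z|^2+\alpha)+M\eta'\omega .
\]
For large $M$, the form $\theta$ is a Hermitian metric and $\varphi$ is $\theta$-psh. Near $Z$ we have $\theta+dd^c\varphi=\alpha+dd^cu$, and off $Z$ the function $\varphi$ is smooth. So the density is bounded on $X$, and it is smooth and positive near the origin. This proves (3).
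\end{example}

\end{document}
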